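\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{question}{Question}[section]
\newtheorem{problem}{Problem}[section]
\newcommand{\R}{\mathbb R}
\begin{document}

\title{Radial symmetry and the Hopf Lemma\\ without a Lipschitz condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

One of the best known applications of Alexandrov's moving planes is the theorem of Gidas, Ni and Nirenberg.

\begin{thm} (\cite{GNN})\ Let $B\subset\R^n$ be a ball, and let $u\in C^2(\overline B)$ be a positive solution of $\Delta u+f(u)=0$ in $B$ which vanishes on $\partial B$. If $f$ is the sum of a Lipschitz function and a nondecreasing function, then $u$ is radially symmetric.
\label{gnn}
\end{thm}

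Its companions are Serrin's theorem \cite{Se} on overdetermined problems, and the symmetry of ground states in $\R^n$, see \cite{LiNi}. These results extend to rotation invariant elliptic equations
\begin{equation}
F(u,\nabla u,\nabla^2u)=0,
\label{eq}
\end{equation}
see \cite{CLi, BN, DS, SS, Si}. A Lipschitz condition in $u$, at least from one side, is used to get a linear inequality for the difference between $u$ and its reflection.

For equations with a variational structure that condition can be removed by integral methods. P.-L. Lions \cite{Lio} did this for $n=2$ and $f>0$. Brock \cite{Br} proved, for continuous $f$ and all $n$, that $u$ is {\it locally symmetric}: the set where $\nabla u\ne0$ is a union of annuli, on each of which $u$ is radial. Zhan \cite{Zh} has recently treated Borel measurable $f$. Dolbeault and Felmer \cite{DF} developed a local moving plane method for certain non-Lipschitz nonlinearities, under additional structural hypotheses.

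Li and Nirenberg \cite{LN1, LN2} met the same obstacle for hypersurfaces whose curvature is ordered in one direction. They proposed to compare two solutions at points where they take the same value, and asked for a Hopf Lemma adapted to such a comparison. For the mean curvature, and for the higher mean curvatures of convex hypersurfaces, their symmetry problem has since been solved in \cite{LYY} and \cite{Gh}, again by variational arguments.

\begin{question} How much regularity in $u$ do the symmetry theorems need when (\ref{eq}) has no variational structure?
\label{q1}
\end{question}

We show that none is needed, except at the levels $c$ for which the constant $c$ solves (\ref{eq}).

Let $n\ge2$, and let $F(s,p,M)$ be defined for $s\ge0$, $p\in\R^n$ and symmetric $n\times n$ matrices $M$. We always assume that
\begin{equation}
F(s,Op,OMO^T)=F(s,p,M)\qquad\mbox{for all } O\in O(n),
\label{F1}
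\end{equation}
and that on each bounded set of arguments there is a constant $\Lambda$ with
\begin{equation}
\begin{gathered}
|F(s,p,M)-F(s,q,M)|\le\Lambda|p-q|,\\
\Lambda^{-1}\operatorname{tr}N\le F(s,p,M+N)-F(s,p,M)\le\Lambda\operatorname{tr}N\quad\mbox{for } N\ge0.
\end{gathered}
\label{F2}
\end{equation}
Continuity in $s$ is not assumed. Our only regularity requirement in $s$ concerns the zeros of $F(s,0,0)$.

\medskip

\noindent{\bf Condition Z.}\ If $F(c,0,0)=0$, then in a neighborhood of $(c,0,0)$, and for some constant $C$, either
\begin{equation}
|F(s,p,M)-F(c,p,M)|\le C|s-c|\log^2|s-c|,
\label{Z1}
\end{equation}
or
\begin{equation}
F(s,p,M)+Cs\ \mbox{ is nondecreasing in } s.
\label{Z2}
\end{equation}

\medskip

Inequality (\ref{Z1}) compares the level $s$ with the single level $c$. It allows $F$ to be discontinuous at levels arbitrarily close to $c$. The main theorem is the following.

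\begin{thm} Let $F$ satisfy (\ref{F1}), (\ref{F2}) and Condition Z. Let $u\in C^{2,\alpha}_{loc}(\Omega)$, $0<\alpha<1$, be a positive solution of (\ref{eq}) in a domain $\Omega\subset\R^n$. Assume one of the following.

(a) $\Omega$ is a ball, $u\in C^2(\overline\Omega)$ satisfies (\ref{eq}) in $\overline\Omega$, and $u=0$ on $\partial\Omega$.

(b) $\Omega$ is bounded and of class $C^2$, $u\in C^2(\overline\Omega)$, and on $\partial\Omega$ we have $u=0$ and $|\nabla u|=constant>0$.

(c) $\Omega=\R^n$, $u\to0$ at infinity, and $F$ is nonincreasing in $s$ on some interval $(0,s_0)$.

\noindent Then $u$ is radially symmetric about some point, and $\partial u/\partial r<0$ in $\Omega$ for $r>0$. In particular, in case (b) the domain is a ball.
\label{main}
\end{thm}

\begin{rem} If $F(s,0,0)>0$ for all $s$, Condition Z is empty. For instance, let $f$ be any positive H\"older continuous function and let $\mathcal M^\pm$ be Pucci's extremal operators. Positive viscosity solutions of $\mathcal M^\pm(\nabla^2u)+f(u)=0$ in a ball, with zero boundary values, are of class $C^{2,\alpha}$ up to the boundary \cite{CC, SS2}. Hence they are radial. The theorem likewise covers $\Delta u+f(u,|\nabla u|)=0$ when $f(s,0)>0$ and $f$ is Lipschitz in its second argument only.
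\end{rem}

\begin{rem} The exponent $2$ in (\ref{Z1}) cannot be increased, even for $\Delta u+f(u)=0$; see Example 5.1. It is the borderline exponent in V\'azquez's strong maximum principle \cite{V}.
\end{rem}

The solution in Example 5.1 is still locally symmetric, as Brock's theorem requires. This raises a second question.

\begin{question} If Condition Z is dropped, are the solutions in case (a) at least locally symmetric?
\label{q2}
\end{question}

The answer is no. Thus Brock's theorem does not extend to the class (\ref{F1}), (\ref{F2}).

\begin{thm} Let $n=2$ and let $B$ be the unit disc. There are a continuous $F$, satisfying (\ref{F1}) and (\ref{F2}) with one constant $\Lambda$, and a solution $u\in C^\infty(\overline B)$ of (\ref{eq}), positive in $B$ and zero on $\partial B$, with the following properties. The function $u$ takes its maximum $c$ on a closed disc. Outside this disc $\nabla u\ne0$, and $u$ is not radial, about any center, on any open set there. The function $F$ is locally Lipschitz for $s\ne c$, and at $c$ it satisfies (\ref{Z1}) with a higher power of the logarithm.
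\label{count}
\end{thm}

The proof of Theorem \ref{main} is global. Li and Nirenberg asked whether there is a local uniqueness theorem for equations which are not Lipschitz at $u=0$ (\cite{LN1}, Problems 7.2 and 7.3). A short construction answers both problems in the negative.

\begin{thm} Let $B^+=\{(t,y)\in\R\times\R^{n-1}\ |\ t^2+|y|^2<\frac14,\ t>0\}$. There are $u,v\in C^\infty(\overline{B^+})$, vanishing to infinite order on $t=0$, with $u>v>0$, $u_t>0$ and $v_t>0$ in $B^+$, which solve the same equation
$$
\Delta w=(1+y_1)^{-2}g(w).
$$
Here $g$ is continuous on $[0,\infty)$ and smooth on $(0,\infty)$.
\label{local}
\end{thm}

We now describe the proof of Theorem \ref{main}. When a moving plane stops, $u$ touches its reflection at some point. If $\nabla u\ne0$ there, comparison at equal values eliminates the dependence of $F$ on $u$. This is known; see \cite{LN1, LN2}, and \cite{KK} for the equivalent hodograph argument. The difficulty lies at the critical points.

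We move the planes in all directions together, so that they stop tangent to a common sphere. Outside that sphere $u$ is monotone in a cone of directions, a fact used for other purposes in \cite{CG}. Call a point {\it flat} if $\nabla u$ and $\nabla^2u$ both vanish there. Section 2 gives a Hopf Lemma at critical points which are not flat, with no hypothesis on $F$ in $s$. Section 3 shows that flat points are incompatible with the monotonicity and Condition Z. This holds even on the sphere itself, where the cone of directions collapses to a ray.

The proof is completed in Section 4. The counterexamples are in Section 5, and Section 6 lists some open problems.

\section{Variations of the Hopf Lemma}

In this section only (\ref{F1}) and (\ref{F2}) are assumed. For arguments in a bounded set we may write
\begin{equation}
F(s,p,M)-F(s,q,N)=a_{ij}(M-N)_{ij}+b\cdot(p-q),
\label{mv}
\end{equation}
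with $\Lambda^{-1}I\le a\le\Lambda I$ and $|b|\le\Lambda$. To obtain $a$ and $b$, mollify $F(s,\cdot,\cdot)$ with a radial kernel, integrate the derivative along the segment, and pass to a subsequential limit. We write $a(\xi,\eta)=a_{ij}\xi_i\eta_j$, and $L$ denotes any operator $a_{ij}\partial_{ij}+b_j\partial_j$ with such bounds. Inequalities for $L$ can be stated with Pucci's operators, so measurability of the coefficients plays no role.

Let $u$ and $v$ be $C^2$ solutions of (\ref{eq}) and let $\nu$ be a unit vector. Suppose that a $C^2$ function $\sigma$ satisfies
\begin{equation}
u(x)=v(y),\qquad y=x-\sigma(x)\nu,\qquad v_\nu(y)\ne0.
\label{shift}
\end{equation}
With the derivatives of $v$ taken at $y$, we have
\begin{equation}
\nabla u=\nabla v-v_\nu\nabla\sigma,\qquad
u_{ij}=v_{ij}-v_{\nu i}\sigma_j-v_{\nu j}\sigma_i+v_{\nu\nu}\sigma_i\sigma_j-v_\nu\sigma_{ij}.
\label{der}
\end{equation}
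The equations for $u$ at $x$ and for $v$ at $y$ involve the same value of $s$. So (\ref{mv}) gives
\begin{equation}
\mathcal L\sigma:=a_{ij}\sigma_{ij}+\Big(\frac{2v_{\nu i}-v_{\nu\nu}\sigma_i}{v_\nu}\,a_{ij}+b_j\Big)\sigma_j=0.
\label{lin}
\end{equation}
We regard $\mathcal L$ as a linear operator with these coefficients.

\begin{lem} Let $u,v$ be $C^2$ near $x_0$ and solve (\ref{eq}) wherever they are positive. Assume that $u(x_0)=v(x_0)$ and $\nabla u(x_0)=\nabla v(x_0)\ne0$.

(i) If $v\ge u>0$ near $x_0$, then $v\equiv u$ near $x_0$.

(ii) There is no ball with $x_0$ on its boundary in which $v>u>0$.
\label{reg}
\end{lem}

\noindent{\bf Proof.}\ Take $\nu$ in the direction of $\nabla v(x_0)$. The implicit function theorem defines $\sigma$ near $x_0$. It has the sign of $v-u$, and $\sigma(x_0)=0$, $\nabla\sigma(x_0)=0$. The coefficients in (\ref{lin}) are bounded. So (i) follows from the strong maximum principle and (ii) from the Hopf Lemma. \hfill$\Box$

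\medskip

In the rest of this section and in the next we write $x=(x',t)$, $t=x_n$.

\begin{prop} Let $u$ be a $C^{2,\alpha}$ solution of (\ref{eq}) near $0$, and let $v(x',t)=u(x',-t)$. If $v>u$ for $t>0$, and $\nabla u(0)=0$, then $0$ is a flat point.
\label{crit}
\end{prop}

\noindent{\bf Proof.}\ On $t=0$ we have $u_t\le0$, with equality at the origin. So $e_n$ is an eigenvector of $A=\nabla^2u(0)$. It follows that $\nabla^2v(0)=A$ and $v-u=O(|x|^{2+\alpha})$.

Suppose that $A\ne0$. Choose a unit vector $\nu$ with $A\nu=k\nu$, $k\ne0$, as follows:

\smallskip
Case 1. If $Ae_n\ne0$, take $\nu=e_n$.

Case 2. If $Ae_n=0$, take $\nu$ orthogonal to $e_n$.
\smallskip

Set $\ell=x\cdot\nu$, and let $\delta>0$ be small. Consider small $x\ne0$ with $\ell\ge\delta|x|$. In the ball of radius $\delta|x|/2$ about $x$ we have $v_\nu(y)=(k+o(1))\,y\cdot\nu$, where $o(1)$ refers to $x\to0$ with $\delta$ fixed. So (\ref{shift}) has a unique solution $y$ in this ball, $\sigma$ is $C^2$, and
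\begin{equation}
\sigma=O(|x|^{1+\alpha}),\qquad k\sigma>0\ \mbox{ for } t>0.
\label{small}
\end{equation}
By (\ref{der}), $\nabla\sigma=o(1)$. The first order coefficients of $\mathcal L$ are therefore $2a_{ij}\nu_i/\ell+o(1)/|x|$. Consequently, for any positive $C^2$ function $\Phi$,
\begin{equation}
\ell\,\mathcal L\Big(\frac\Phi\ell\Big)=a_{ij}\Phi_{ij}+o(1)\Big(\frac{|\nabla\Phi|}{|x|}+\frac{\Phi}{|x|^2}\Big).
\label{conj}
\end{equation}

In Case 2 we also have
\begin{equation}
a(\nu,e_n)=o(1).
\label{off}
\end{equation}
The argument for this is that of \cite[Lemma 4.1]{Si}. The mollified $F$ still satisfies (\ref{F1}). Hence its derivatives satisfy
$$
F_{M_{ij}}(KM-MK)_{ij}+F_p\cdot Kp=0
$$
for every antisymmetric $K$. For $K=\nu\otimes e_n-e_n\otimes\nu$ we have $KA-AK=-k(\nu\otimes e_n+e_n\otimes\nu)$. Thus $|F_M(\nu,e_n)|\le C(|p|+|M-A|)$. Both endpoints of the segment used in (\ref{mv}) tend to $(0,A)$, and (\ref{off}) follows.

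Fix $1<\gamma<1+\alpha/2$, and set $\psi_1=t-\delta|x|$, $\psi_2=\ell-\delta|x|$. In Case 1 let $\Phi=\psi_1^\gamma$ in the cone $\mathcal C=\{\psi_1>0\}$. In Case 2 let $\Phi=(\psi_1\psi_2)^\gamma$ in the cone $\mathcal C=\{\psi_1>0,\ \psi_2>0\}$. Then
$$
\frac{a_{ij}\Phi_{ij}}{\Phi}
=\sum_m\Big(\gamma(\gamma-1)\frac{a(\nabla\psi_m,\nabla\psi_m)}{\psi_m^2}
+\gamma\frac{a_{ij}\partial_{ij}\psi_m}{\psi_m}\Big)
+2\gamma^2\frac{a(\nabla\psi_1,\nabla\psi_2)}{\psi_1\psi_2},
$$
where the terms containing $\psi_2$ are absent in Case 1. We have $\psi_m\le|x|$ and $|\nabla^2\psi_m|\le C\delta/|x|$. In Case 2, (\ref{off}) gives $a(\nabla\psi_1,\nabla\psi_2)=O(\delta)+o(1)$. So if $\delta$ and then $r$ are chosen small, the right side is at least a positive constant times $\sum\psi_m^{-2}$ in $\mathcal C\cap B_r$. This also dominates the error in (\ref{conj}), and hence $\mathcal L(\Phi/\ell)>0$ there.

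For small $\kappa>0$ we have $|\sigma|\ge\kappa\Phi/\ell$ on the boundary of $\mathcal C\cap B_r$, both sides tending to $0$ at the vertex. By the maximum principle the inequality holds inside. But $\Phi/\ell$ is homogeneous of degree at most $2\gamma-1<1+\alpha$. This contradicts (\ref{small}). \hfill$\Box$

\medskip

The next lemma is needed only in case (b). Its key point, that the constancy of $|\nabla u|$ yields an oblique derivative condition for $\sigma$, is due to Sirakov \cite{Si}.

\begin{lem} Let $u$ and $\Omega$ be as in case (b), and let $0\in\partial\Omega$ have inner normal $e_1$. Extend $u$ as a $C^2$ function near $0$, and set $v(x',t)=u(x',-t)$. Then $v>u$ cannot hold throughout $\Omega\cap\{t>0\}$ near $0$.
\label{corner}
\end{lem}

\noindent{\bf Proof.}\ Suppose that it does. Then $u_t\le0$ on $\partial\Omega\cap\{t=0\}$ near $0$, with equality at $0$. So $u_{tj}(0)=0$ for $1<j<n$. Differentiating $|\nabla u|^2$ along $\partial\Omega$ gives $u_{t1}(0)=0$. Thus $v-u=o(|x|^2)$.

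Define $\sigma$ by (\ref{shift}) with $\nu=e_1$. Then $\sigma=o(|x|^2)$. In $\Omega\cap\{t>0\}$ it is positive and satisfies (\ref{lin}), with bounded coefficients. For $x\in\partial\Omega$ we have $|\nabla u(x)|=|\nabla v(y)|$, so by (\ref{der})
\begin{equation}
\beta\cdot\nabla\sigma=0\ \mbox{ on }\partial\Omega,\qquad
\beta:=\frac{\nabla u(x)+\nabla v(y)}{2|\nabla u(x)|}=e_1+o(1).
\label{obl}
\end{equation}
The Hopf Lemma now shows that $\sigma>0$ on $\partial\Omega\cap\{t>0\}$ as well.

Let $\psi=t-\delta(2|x|-x_1)$ and $D=\Omega\cap B_r\cap\{\psi>0\}$. Note that $t\ge\delta|x|$ in $\overline D$. For small $\delta$ and then small $r$ we have $\mathcal L(\psi^2)>0$ in $D$, and $\beta\cdot\nabla\psi=\delta+o(1)>0$ on $\partial\Omega\cap B_r\setminus\{0\}$. Choose $\kappa>0$ with $\sigma\ge\kappa\psi^2$ on $\overline D\cap\partial B_r$. A negative minimum of $\sigma-\kappa\psi^2$ over $\overline D$ cannot occur where $\psi=0$, nor in $D$, nor, by (\ref{obl}), on $\partial\Omega$. So $\sigma\ge\kappa\psi^2$ in $D$, contrary to $\sigma=o(|x|^2)$. \hfill$\Box$

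\section{Flat points}

\begin{prop} Let $F$ satisfy (\ref{F1}), (\ref{F2}) and Condition Z, and let $u$ be a $C^{2,\alpha}$ solution of (\ref{eq}) near $0$. Assume that $u(0,t)<u(0)$ for small $t>0$, and that for some $\theta,r_0>0$,
\begin{equation}
-u_t\ge\theta\sqrt t\,|\nabla u|\qquad\mbox{in } D=\{t>|x|^2,\ |x|<r_0\}.
\label{cone}
\end{equation}
Then $0$ is not a flat point.
\label{flat}
\end{prop}

\noindent{\bf Proof.}\ Suppose that $0$ is flat, and let $c=u(0)$. Then $F(c,0,0)=0$, so Condition Z applies. We decrease $r_0$ when necessary. Set
$$
U=c-u=O(|x|^{2+\alpha}),\qquad w_\tau(x)=U(x+\tau e_n)-U(x),\quad\tau>0.
$$
By (\ref{cone}), $w_\tau(x)\ge0$ if $x$ and $x+\tau e_n$ lie in the convex set $D$.

If (\ref{Z2}) holds, then $Lw_\tau\le Cw_\tau$. Dividing by $\tau$ and letting $\tau\to0$, we see that $U_t\ge0$ satisfies $\mathcal M^-(\nabla^2U_t)-\Lambda|\nabla U_t|\le CU_t$ in $D$, in the viscosity sense. It does not vanish identically, and $U_t(0)=0$. The strong maximum principle and the Hopf Lemma give $U_{tt}(0)>0$, a contradiction.

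From now on we assume (\ref{Z1}), and we write $\omega(s)=s\log^2s$. For small arguments $\omega$ is increasing, and $\omega(\kappa s)\le\max\{\sqrt\kappa,\kappa\}\,\omega(s)$. Applying (\ref{mv}) at the level $c$ we find
\begin{equation}
|Lw_\tau(x)|\le C\omega(|U(x)|)+C\omega(|U(x+\tau e_n)|).
\label{weq}
\end{equation}
The right side does not become small with $\tau$, so we have to work with finite differences.

\medskip

\noindent{\it Step 1. Local estimates.}\ For $\rho\le t/10$ and $B_{8\rho}(x)\subset D$ put
$$
E(x,\rho)=\rho^2\,\omega\Big(\sup_{B_{8\rho}(x)}|U|\Big).
$$
The Krylov--Safonov Harnack inequality \cite[Chapter 9]{GT}, applied to (\ref{weq}) in $B_{6\rho}(x)$, gives
\begin{equation}
\sup_{B_{5\rho}(x)}w_\tau\le C\Big(\inf_{B_{5\rho}(x)}w_\tau+E(x,\rho)\Big),\qquad0<\tau\le2\rho.
\label{har}
\end{equation}
If $\rho/2\le\rho'\le2\rho$, then $w_\rho(x)\le w_{\rho'}(x)+w_{\rho'}(x+\rho'e_n)$. So there is $C_0\ge2$ with
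\begin{equation}
w_\rho(x)\le C_0\big(w_{\rho'}(y)+E(x,\rho)\big)\quad\mbox{for } |y-x|\le\rho,\ \ \rho/2\le\rho'\le2\rho.
\label{step}
\end{equation}
Next let $y,z\in B_\rho(x)$ and $|y-z|\le\theta\rho\sqrt{t/5}$. By (\ref{cone}), $U$ is nondecreasing along the segment from $z$ to $y+\rho e_n$. Hence $U(z)-U(y)\le w_\rho(y)$. Adding at most $Ct^{-1/2}$ such inequalities and using (\ref{har}), we obtain
\begin{equation}
\operatorname*{osc}_{B_\rho(x)}U\le Ct^{-1/2}\big(w_\rho(x)+E(x,\rho)\big).
\label{osc}
\end{equation}

\noindent{\it Step 2. A weight.}\ Let $N=2+11\log C_0$, and for $t>0$ set
$$
R(x)=|x|\Big(\frac{|x|}t\Big)^N.
$$
Then $t\le|x|\le R(x)$. Fix $R_0$ so small that $R(x)\le R_0$ implies $B_{4t/5}(x)\subset D$. This is possible since $R(x)\le1$ implies $t\ge|x|^{3/2}$. The set $\{R\le R_0\}\cup\{0\}$ is compact. A computation gives
\begin{equation}
t^2|\nabla\log R|^2=N^2-(N^2-1)\frac{t^2}{|x|^2}\in[1,N^2].
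\label{hyp}
\end{equation}
By the {\it descending curve} from a point we mean the curve of steepest descent of $R$, parametrized by arc length in the hyperbolic metric $|dx|/t$. It exists for all time, and along it $\log R$ decreases at rate at least $1$.

Let $k\in[2+\alpha,\infty]$ be the supremum of the $K$ for which $|U|/R^K$ is bounded on $\{R\le R_0\}$. We show that neither $k=\infty$ nor $k<\infty$ is possible.

\medskip

\noindent{\it Step 3. The case $k=\infty$.}\ For each $K$, the quotient $|U|/R^K$ tends to $0$ as $x\to0$ in $\{R\le R_0\}$. So it attains its maximum on that set at a point $x_0$. Put $m=|U(x_0)|$. Comparison with fixed points $(0,t)$, where $U>0$, shows that $R(x_0)\to0$ as $K\to\infty$, and that for large $K$
\begin{equation}
1>m\ge R(x_0)^K\ge t_0^K,
\label{low}
\end{equation}
where $t_0$ is the height of $x_0$.

Fix $A$ with $C_0e^{1-A/2}\le1/2$. Take $K$ large and set $h=A/K$. Let $x_j$ be the point at time $jh$ on the descending curve from $x_0$, let $t_j$ be its height, and let $\rho_j=2ht_j$. Then $|x_{j+1}-x_j|\le\rho_j$ and $e^{-h}\le\rho_{j+1}/\rho_j\le e^h$. By (\ref{hyp}), on $B_{8\rho_j}(x_j)$ we have $\log R\le\log R(x_0)+(80N-j)h$. The choice of $x_0$ then gives
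$$
|U|\le Cme^{-jA}\ \mbox{ on } B_{8\rho_j}(x_j),\qquad E(x_j,\rho_j)\le C\rho_0^2\,e^{j(1-A/2)}\omega(m),
$$
with $C$ independent of $K$ and $j$. In particular $C_0^jw_{\rho_j}(x_j)\to0$. Iterating (\ref{step}), and using (\ref{low}), we get
$$
w_{\rho_0}(x_0)+E(x_0,\rho_0)\le C\rho_0^2\,\omega(m)\le C\frac{t_0^2}{K^2}\,m\log^2m\le Cm\,t_0^2\log^2t_0.
$$
It is here that the exponent $2$ in (\ref{Z1}) is used. Since $|U(x_1)|\le me^{-A}\le m/2$, (\ref{osc}) yields $m/2\le Cm\,t_0^{3/2}\log^2t_0$. This is false for large $K$, because $t_0\to0$.

\medskip

\noindent{\it Step 4. The case $k<\infty$.}\ There are points where $|U|\ge R^{k+1}$ and $R=\varepsilon$ is arbitrarily small. For such $\varepsilon$ let
$$
\Theta(r)=\max\{r/\varepsilon,\ (r/\varepsilon)^{k+2}\},
$$
and let $x_0$ maximize $|U|/\Theta(R)$ on $\{R\le R_0\}$. The maximum exists, since $U/R\to0$ at the origin, and it is at least $\varepsilon^{k+1}$. Put $m=|U(x_0)|$ and $R_*=R(x_0)$. From $m\ge\varepsilon^{k+1}\Theta(R_*)\ge R_*^{k+2}/\varepsilon$ we see that $R_*\to0$ as $\varepsilon\to0$. Moreover
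\begin{equation}
m\ge R_*^{k+2},\qquad |U|\le m\max\{R/R_*,\ (R/R_*)^{k+2}\}\ \mbox{ on }\{R\le R_0\}.
\label{peak}
\end{equation}
The constants below do not depend on $\varepsilon$.

We first estimate $W(r):=w_r(re_n)$. Let $q\ge10$ be an integer and let $r$ be small, depending on $q$. Put $\tau=r/q$ and
$$
S(r)=\sup\{|U(x)|\ :\ |x|\le4r,\ t\ge\tau/2\}.
$$
At one of the points $(r+i\tau)e_n$, $0\le i<q$, we have $w_\tau\ge W(r)/q$. The Harnack inequality then gives $w_\tau\ge W(r)/(Cq)-Cr^2\omega(S(r))$ in the ball of radius $r/2$ about $(r+\tau/2)e_n$. In the concentric ball of radius $r$ we have $w_\tau\ge0$, and the point $\tau e_n$ is at distance $r/(2q)$ from its boundary. Hopf's barrier in the annulus between the two balls gives
$$
W(r/q)=w_\tau(\tau e_n)\ge c_1q^{-2}W(r)-Cr^2\omega(S(r)),
$$
with $c_1>0$ independent of $q$. Fix $q$ so that $c_1\ge q^{-\alpha/2}$. For $r\le R_*$, (\ref{peak}) gives $S(r)\le Cmr/R_*$, and so
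$$
W(r)\le q^{2+\alpha/2}\,W(r/q)+Cr^2(r/R_*)^{1/2}\omega(m).
$$
We iterate this inequality. The remainder tends to zero because $W(r)=O(r^{2+\alpha})$, and the series converges because $\alpha<1$. Thus
\begin{equation}
W(r)\le Cr^2\omega(m)\qquad\mbox{for } r\le R_*.
\label{axis}
\end{equation}

Now let $R(x)\le R_*$ and $r=|x|$. Go from $x$ vertically to $(x',r)$, and then horizontally to $re_n$. Apply (\ref{step}) along this path, with $\rho$ equal to one tenth of the current height. At most $12+11\log(r/t)$ steps are needed. On all the balls involved $R\le CR_*$, so each error term is at most $Cr^2\omega(m)$. At the end we use $w_{r/10}(re_n)\le W(r)$ and (\ref{axis}). The result is
$$
w_{t/10}(x)+E(x,t/10)\le C(r/t)^{N-2}r^2\omega(m).
$$
By (\ref{osc}) and the definition of $R$,
$$
\operatorname*{osc}_{B_{t/10}(x)}U\le CR_*^{3/2}\omega(m)\qquad\mbox{whenever } R(x)\le R_*.
$$
Finally, follow the descending curve from $x_0$ for time $1$. This arc is covered by a chain of twenty such balls. At its end $|U|\le m/e$, by (\ref{peak}). Hence
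$$
m/2\le CR_*^{3/2}\,m\log^2m\le Cm\,R_*^{3/2}\log^2R_*.
$$
This is false for small $\varepsilon$, and the proposition is proved. \hfill$\Box$

\section{Proof of Theorem \ref{main}}

In case (a) take the center of the ball as origin. In cases (b) and (c) take a maximum point of $u$ as origin. Extend $u$ by zero outside $\Omega$. For a unit vector $e$ and $\mu\ge0$ let $x^{e,\mu}=x-2(x\cdot e-\mu)e$. Call $\mu$ {\it admissible} if
\begin{equation}
u(x)\le u(x^{e,\mu})\qquad\mbox{for all unit vectors } e \mbox{ and all } x \mbox{ with } x\cdot e>\mu.
\label{adm}
\end{equation}

There is a compact set $K$ such that, if the inequality fails for some $e$ and $\mu$, then it fails at some $x\in K$. In cases (a) and (b) take $K=\overline\Omega$. In case (c) take $K=\{u\ge s_0\}$. To see that this works, let $v(x)=u(x^{e,\mu})$. Then $v-u$ attains a negative minimum in the half space. Near a minimum point outside $K$ we have $v<u<s_0$, so $F(u,\nabla v,\nabla^2v)\le0$ and $L(v-u)\le0$. If no minimum point were in $K$, the strong maximum principle would make $v-u$ a negative constant, which is impossible.

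So all large $\mu$ are admissible. Let $\lambda\ge0$ be the least number such that all $\mu\ge\lambda$ are admissible. Then $u$ is nonincreasing in the direction $e$ in $\{x\cdot e\ge\lambda\}$, and
\begin{equation}
e\cdot\nabla u(x)\le0\qquad\mbox{if } x\in\Omega,\ |e|=1,\ x\cdot e\ge\lambda.
\label{mon}
\end{equation}

\begin{lem} No point $z\in\Omega\setminus\{0\}$ with $|z|\ge\lambda$ is flat, and no point $z\in\Omega$ with $|z|>\lambda$ is critical.
\label{nocrit}
\end{lem}

\noindent{\bf Proof.}\ Let $z$ be a critical point with $|z|>\lambda$. For every $e$ with $z\cdot e>\lambda$, the function $u_e$ has a local maximum at $z$, by (\ref{mon}). So $\nabla^2u(z)e=0$ for an open set of $e$, and $z$ is flat. It therefore suffices to prove the first statement.

Suppose that $z\ne0$ is flat and $|z|\ge\lambda$. Let $e=z/|z|$. On the ray from $z$ in the direction $e$, the function $u$ is nonincreasing and tends to $0$. Let $z'$ be the last point of the ray where $u=u(z)$. If $z'\ne z$, then $|z'|>\lambda$ and $u_e(z')=0$. By (\ref{mon}), applied to the directions close to $e$, the point $z'$ is critical, and hence flat. So we may assume that $u(z+te)<u(z)$ for $t>0$.

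Let $x$ be small, $t=x\cdot e>|x|^2$, and let $e'$ be a unit vector with $|e'-e|\le\delta\sqrt t$. For small fixed $\delta>0$,
$$
(z+x)\cdot e'\ge|z|-\tfrac12|z|\delta^2t+t-\delta t\ge\lambda.
$$
Thus $e'\cdot\nabla u(z+x)\le0$ for all such $e'$. This gives (\ref{cone}) in coordinates centered at $z$, and contradicts Proposition \ref{flat}. \hfill$\Box$

\medskip

If $\lambda=0$, then (\ref{adm}), used for $e$ and $-e$, shows that $u$ is symmetric about every hyperplane through the origin. Together with (\ref{mon}) and Lemma \ref{nocrit}, this gives the theorem.

Suppose then that $\lambda>0$. There are $\mu_j\uparrow\lambda$, unit vectors $e_j$ and points $x_j\in K$ with
\begin{equation}
x_j\cdot e_j>\mu_j,\qquad u(x_j)>u(y_j),\qquad y_j:=x_j^{e_j,\mu_j}.
\label{viol}
\end{equation}
We may assume that $e_j\to e$, $x_j\to\bar x\in\overline\Omega$ and $y_j\to\bar y=\bar x^{e,\lambda}$. Let $v(x)=u(x^{e,\lambda})$ and $\Sigma=\Omega\cap\{x\cdot e>\lambda\}$. We claim that
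\begin{equation}
v>u\qquad\mbox{in }\Sigma.
\label{strict}
\end{equation}

In $\Sigma$ we have $v\ge u>0$, so $v$ solves (\ref{eq}) there, and $\nabla u\ne0$ by Lemma \ref{nocrit}. If (\ref{strict}) fails, Lemma \ref{reg}(i) gives $v\equiv u$ in a component of $\Sigma$. This component, its reflection, and their common boundary points in $\Omega$ form a subset of $\Omega$ which is open and closed. So $\Omega$ and $u$ are symmetric about $x\cdot e=\lambda$. In case (a) this is absurd. In cases (b) and (c) it makes $2\lambda e$ a maximum point of $u$, contrary to Lemma \ref{nocrit}. This proves (\ref{strict}).

We now rule out each possible position of $\bar x$.

\medskip

\noindent{\it The point $\bar x$ lies in $\Omega$.}\ By (\ref{viol}) and (\ref{strict}), $\bar x=\bar y$. By (\ref{viol}) and (\ref{mon}), $u_e(\bar x)=0$, so that $\nabla u(\bar x)=\nabla v(\bar x)$. Lemma \ref{reg}(ii) shows that $\bar x$ is critical, and then Proposition \ref{crit} shows that it is flat. This contradicts Lemma \ref{nocrit}. Case (c) is now complete.

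\medskip

\noindent{\it The point $\bar x$ lies on $\partial\Omega$, in case (b).}\ Near $\partial\Omega$ we now use a $C^2$ extension of $u$. It is negative just outside $\overline\Omega$, so (\ref{viol}) and (\ref{strict}) remain valid. If $\bar x\ne\bar y$, then $\bar y\in\partial\Omega$, and near $\bar x$ the domain $\Omega$ lies inside its reflection. The two boundaries are therefore tangent at $\bar x$, and $\nabla u(\bar x)=\nabla v(\bar x)\ne0$. This contradicts Lemma \ref{reg}(ii).

If $\bar x=\bar y$, then $u_e(\bar x)\ge0$ by (\ref{viol}). Strict inequality would contradict (\ref{mon}) at the points $\bar x+\varepsilon e$. So $e$ is tangent to $\partial\Omega$ at $\bar x$, and (\ref{strict}) contradicts Lemma \ref{corner}.

\medskip

\noindent{\it The point $\bar x$ lies on $\partial\Omega$, in case (a).}\ We argue as in \cite{GNN}. If $\bar x\ne\bar y$, then $|\bar y|<|\bar x|$ and $u(\bar y)>0=u(\bar x)$, contrary to (\ref{viol}). So $\bar x=\bar y$ and $\bar x\cdot e=\lambda>0$. The segment from $y_j$ to $x_j$ lies in $\Omega$ and contains a point where $u_{e_j}>0$. From that point move in the direction $e_j$ to $\partial\Omega$, where $u_{e_j}\le0$. Letting $j\to\infty$ we conclude that $\nabla u(\bar x)=0$ and $u_{ee}(\bar x)\le0$.

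On $\partial\Omega$ we have $u=0$ and $u_\nu\ge0$, where $\nu$ is the inner normal. It follows that $\nabla^2u(\bar x)$ is a nonnegative multiple of $\nu\otimes\nu$. Since $\nu\cdot e\ne0$, the point $\bar x$ is flat, and $F(0,0,0)=0$. Either alternative in Condition Z now gives $Lu\le C\omega(u)$ near $\bar x$.

But this implies $u_\nu(\bar x)>0$, as in \cite{V}. Indeed, let $d$ be the distance to the boundary of a small ball in $\Omega$ which touches $\partial\Omega$ at $\bar x$, and let
$$
\phi=\exp\big(-|\log\varepsilon|\,e^{-Ad}\big)-\varepsilon.
$$
As a function of $d$ it satisfies $\phi'=A(\phi+\varepsilon)|\log(\phi+\varepsilon)|$. Choose $A$ large and then $\varepsilon$ small. Then $L\phi>C\omega(\phi)$ in the annulus where $d$ is less than half the radius, and $\phi\le u$ on the boundary of this annulus. Since $\omega$ is increasing, $\phi\le u$ in the annulus. So $u_\nu(\bar x)\ge\phi'(0)>0$.

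This last contradiction shows that $\lambda=0$, and completes the proof of Theorem \ref{main}. \hfill$\Box$

\section{Counter examples}

The first example is a variant of the one with a plateau in \cite{GNN}.

\medskip

\noindent{\bf Example 5.1.}\ Let $\beta>0$, $c=1/e$ and $|x_0|=1$. In the ball $|x|\le4$ set
$$
u=\begin{cases}
c-\exp\big(-(|x|-3)^{-\beta}\big),&|x|>3,\\
c+\exp\big(-(1-|x-x_0|^2)^{-\beta}\big),&|x-x_0|<1,\\
c&\mbox{elsewhere.}
\end{cases}
$$
Then $u$ is smooth, positive inside, zero on the boundary, and not radial. It solves $\Delta u+f(u)=0$, where $f$ is smooth for $s\ne c$ and $|f(s)|\le C|s-c|\,\big|\log|s-c|\big|^{2+2/\beta}$ near $c$. So the exponent in (\ref{Z1}) is optimal.

\medskip

The solution in Theorem \ref{count} is built from infinitely many thin rings. For $\Delta u+f(u)=0$, the integral of $|\nabla u|^2\nu$ over a level curve with normal $\nu$ does not depend on the level. A small nonlinear term in the Hessian will make this integral decay geometrically from ring to ring. The next lemma provides that term.

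We write $\xi=\cos\theta$, and for a function $f(\xi)$ we put $\langle f\rangle=\int_0^{2\pi}f(\cos\theta)\cos\theta\,d\theta$. Let $a_k=1/3$ for even $k$ and $a_k=1/2$ for odd $k$, and let
$$
f_k(\xi)=\frac{(1-a_k^2)^{3/2}}{a_k(1+a_k\xi)^2}.
$$
Then $f_k>0$ and $f_k'<0$ on $[-1,1]$, and $\langle f_k\rangle=-2\pi$.

\begin{lem} For $\mu<1$ close to $1$ there are $\varphi_k\in C^\infty([-1,1])$ and $\gamma_k\in C_c^\infty(\R)$, depending only on $\mu$ and the parity of $k$, such that
\begin{equation}
f_k-\mu f_{k+1}=\varphi_k+\gamma_k(\varphi_k),\qquad\langle\varphi_k\rangle=0.
\label{dec}
\end{equation}
As $\mu\to1$, $\gamma_k\to0$ in $C^1$ and $\varphi_k$ stays bounded in $C^1$.
\end{lem}

\noindent{\bf Proof.}\ Let $G_\mu=f_k-\mu f_{k+1}$. The ratio $f_k'/f_{k+1}'$ is strictly monotone, and it is not $1$ at $\xi=0$. So $G_1'$ has at most one zero, and $G_1'(0)\ne0$. Since $\langle G_1\rangle=0$, the function $G_1$ is not monotone. It therefore has a strict global extremum at an interior point $\xi\ne0$. Let $\zeta\ge0$ be a smooth bump concentrated near the extreme value. Then $\langle\zeta(G_1)\rangle\ne0$. Set
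$$
\varphi_k=G_\mu+\delta\,\zeta(G_\mu),\qquad\delta=-\langle G_\mu\rangle/\langle\zeta(G_\mu)\rangle.
$$
As $\mu\to1$ we have $\delta\to0$. Define $\gamma_k$ so that $y+\gamma_k(y)$ is the inverse of $y+\delta\zeta(y)$. \hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{count}.}\ Fix $\mu<1$ so close to $1$ that $|\gamma_k'|\le1/100$, and that for all $\chi,\tilde\chi\in[0,1]$ the function
\begin{equation}
f_k-\chi\varphi_k-\tilde\chi\gamma_k(\varphi_k)=(1-\chi)f_k+\chi\mu f_{k+1}+(\chi-\tilde\chi)\gamma_k(\varphi_k)
\label{pos}
\end{equation}
is positive and has negative derivative on $[-1,1]$. Since $\langle\varphi_k\rangle=0$, there is a smooth function $T_k(\xi)$, depending only on the parity of $k$, with $(1+\partial_\theta^2)T_k=\varphi_k$.

Let $\varepsilon_k=(k+k_0)^{-2}$, with $k_0$ large, and let $t_*=2\sum_{k\ge0}\varepsilon_k$. Divide $[0,t_*)$ into consecutive intervals $I_0,J_0,I_1,J_1,\dots$, where $I_k$ and $J_k$ have length $\varepsilon=\varepsilon_k$. Estimates written with $O(\cdot)$ are uniform in $k$ and $k_0$, and hold for any fixed number of derivatives in $\xi$. All cutoff functions of $t$ are chosen so that each derivative is bounded by a power of $1/\varepsilon$.

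We shall define a smooth positive function $P(\xi,t)$, and then set
$$
h=\sqrt P,\quad h_0(t)=h(0,t),\quad V=\frac{h_0}h,\quad H=1-\int_0^tV\,dt,\quad s(t)=\int_0^th_0\,dt.
$$
The level curve $u=s(t)$ will be the convex curve with support function $H(\cos\theta,t)$. Its radius of curvature is $\rho=H+H_{\theta\theta}$.

\medskip

\noindent{\it Definition of $P$ on $J_k$.}\ Let $r(t)=1-t-\varepsilon^2T_k(0)$. Let $B_k(t)\ge0$ be smooth, supported in the interior of $J_k$, and equal to its maximum except within $\varepsilon^3$ of the endpoints. Normalize it so that the function $\chi$ given by
\begin{equation}
\chi'=2\varepsilon^2B_k/r^2
\label{chi}
\end{equation}
increases from $0$ to $1$ across $J_k$. The maximum of $B_k$ then lies between $\varepsilon^{-3}/8$ and $\varepsilon^{-3}$. Let $\tilde\chi$ increase from $0$ to $1$ inside the middle third of $J_k$, with $\tilde\chi'\le6/\varepsilon$. Set
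$$
P=\mu^k\big(B_k+f_k-\chi\varphi_k-\tilde\chi\gamma_k(\varphi_k)\big).
$$
By (\ref{dec}), $P=\mu^kf_k$ near the left end of $J_k$ and $P=\mu^{k+1}f_{k+1}$ near the right end. Also $V-1=O((1+B_k)^{-1})$, so the integral of $V-1$ over any subinterval of $J_k$ is $O(\varepsilon^3)$.

\medskip

\noindent{\it Definition of $P$ on $I_k$.}\ Put
$$
Y_k=\varepsilon_k^2(T_k-T_k(0)),\qquad E_0=-Y_0,\qquad E_k=Y_{k-1}-Y_k-\int_{J_{k-1}}(V-1)\,dt.
$$
Then $E_k=O(\varepsilon^2)$ and $E_k(0)=0$. Let $\eta_k(t)$ be supported in the interior of $I_k$, with integral $1$, $|\eta_k|\le C/\varepsilon$ and $|\eta_k'|\le C/\varepsilon^2$. Set
$$
P=\mu^kf_k(0)\,(1+a_k\xi+\eta_kE_k)^{-2},\qquad\mbox{so that}\quad V=1+a_k\xi+\eta_kE_k.
$$
Near both ends of $I_k$ we have $P=\mu^kf_k$. Thus $P$ is smooth on $[-1,1]\times[0,t_*)$.

\medskip

\noindent{\it The function $u$.}\ The choice of $E_k$ gives $H=1-t-\xi\sum_{j\le k}a_j\varepsilon_j+Y_k$ at the right end of $I_k$. Hence $\rho=1-t+O(\varepsilon^2)\ge1/2$ everywhere, and
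\begin{equation}
\rho=r+\varepsilon^2\varphi_k+O(\varepsilon^3)\qquad\mbox{on } J_k.
\label{rho}
\end{equation}
Let $\nu=(\cos\theta,\sin\theta)$, $\tau=\nu_\theta$ and $X=H\nu+H_\theta\tau$. Then $X_\theta=\rho\tau$ and $X_t=-V\nu-V_\theta\tau$. So the curves $X(\cdot,t)$ are convex and nested, and they foliate the region between $\partial B$ and a limiting circle of radius $1-t_*$. Define $u(X)=s(t)$ in this region, and $u=c:=s(t_*)$ on the limiting disc. Then $\nabla u=-h\nu$. Differentiating in $\theta$ and $t$ gives
\begin{equation}
u_{\tau\tau}=-\frac h\rho,\qquad u_{\nu\tau}=-\frac{h_\theta}\rho,\qquad u_{\nu\nu}=\frac{P_t}{2h_0}-\frac{h_\theta^2}{h\rho}.
\label{hess}
\end{equation}
On $I_k\cup J_k$ each derivative of $u$ is bounded by $\mu^{k/2}$ times a power of $1/\varepsilon_k$. These bounds tend to zero, so $u\in C^\infty(\overline B)$.

Put $d=d(t)=\mu^k/h_0$ on $I_k\cup J_k$. The definition of $P$ and (\ref{pos}) show that
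\begin{equation}
d\le Ch_0,\qquad h-h_0=O(d),\qquad-h_\xi\ge d/C.
\label{hx}
\end{equation}
In particular $|\nabla u|$ is not constant on any arc of any of the level curves. So $u$ is not radial on any open subset of $\{u<c\}$.

\medskip

\noindent{\it The equation.}\ On $I_k$ we have $P_t=O(\mu^k)$, and $d$ is comparable to $h_0$. So $\Delta u=O(d)$ there. On $J_k$ we have $h_0=d\,(B_k+O(1))$. From (\ref{chi}), (\ref{rho}) and (\ref{hx}) we get
\begin{equation}
u_{\tau\tau}=-\frac{h_0}r+\frac{h_0\varepsilon^2}{r^2}\varphi_k+O(d)=-\frac{h_0}r+\frac d2\chi'\varphi_k+O(d),
\label{tt}
\end{equation}
while (\ref{hess}) gives
$$
u_{\nu\nu}=\frac d2\big(B_k'-\chi'\varphi_k-\tilde\chi'\gamma_k(\varphi_k)\big)+O(d).
$$
Therefore
\begin{equation}
\Delta u=\mbox{(a function of $t$)}-\frac d2\tilde\chi'\gamma_k(\varphi_k)+O(d)\qquad\mbox{on } J_k.
\label{lap}
\end{equation}

In the middle third of $J_k$ we have $B_k'=0$ and $d\le8\varepsilon^3h_0$. There $u_{\nu\nu}=O(\varepsilon^2h_0)$ and $u_{\nu\tau}^2=O(d^2)$. So by (\ref{tt}) the smaller eigenvalue of $\nabla^2u$ is
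\begin{equation}
\lambda_{\min}(\nabla^2u)=h_0\Big(-\frac1r+\frac{\varepsilon^2}{r^2}\varphi_k+O(\varepsilon^3)\Big).
\label{eig}
\end{equation}
For $t$ in this middle third, define
$$
\Gamma(s(t),y)=\frac d2\,\tilde\chi'\,\gamma_k\Big(\frac{r^2}{\varepsilon^2}\Big(\frac y{h_0}+\frac1r\Big)\Big),
$$
and let $\Gamma=0$ at all other levels. Then $|\Gamma_y|\le24r^2\sup|\gamma_k'|\le1/2$. By (\ref{lap}) and (\ref{eig}), the function
$$
W=\Delta u+\Gamma(u,\lambda_{\min}(\nabla^2u))
$$
satisfies $|W_\xi|\le Cd$ for all $t<t_*$. By (\ref{hx}), $|W_\xi|\le C|h_\xi|$. So on each level curve we can write $W=-g(s(t),h)$, where $g$ is Lipschitz in $h$ with a constant independent of $t$. Extend $g(s,\cdot)$ by constants beyond the two ends of the range of $h$, and put $g=0$ for $s\ge c$. Then $u$ solves (\ref{eq}) with
$$
F(s,p,M)=\operatorname{tr}M+\Gamma(s,\lambda_{\min}(M))+g(s,|p|).
$$

This $F$ satisfies (\ref{F1}) and (\ref{F2}) with one constant $\Lambda$, and it is locally Lipschitz for $s\ne c$. For $t\in I_k\cup J_k$, the quantity $|\Gamma|+|g|$ is at most $\mu^{k/2}$ times a power of $k+k_0$. The ratio $(c-s(t))/\mu^{k/2}$ is bounded above and below by powers of $k+k_0$. Hence, for some $q$ and for $s$ near $c$,
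$$
|F(s,p,M)-F(c,p,M)|\le C|s-c|\,\big|\log|s-c|\big|^q.
$$
In particular $F$ is continuous. Theorem \ref{count} is proved. \hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{local}.}\ Define $x\in[0,1)$ by $\sinh x=t/(1+y_1)$, and let $b(x)=\tanh x$. For a function of $x$ alone,
$$
\Delta\,U(x)=(1+y_1)^{-2}(U''+bU').
$$
So we look for two solutions $U$ and $V$ of one equation $U''+bU'=g(U)$. Let
$$
\phi(x)=x+\delta(x),\qquad\delta(x)=\int_0^x\Big(e^{-1/z}\sin^2\frac1z+e^{-5/z}\Big)dz,
$$
and require that $V(\phi(x))=U(x)$. Put $p=U'$ and $m=1-(\phi')^{-2}$. The condition $(V''+bV')\circ\phi=U''+bU'$ becomes the linear equation
$$
mp'+\tfrac12m'p=mKp,\qquad K:=\frac1m\Big(\frac{b(\phi)}{\phi'}-b\Big).
$$
It has the positive solution $p=m^{-1/2}\exp(-\int_x^1K)$ on $(0,1]$.

We claim that $p$ and all its derivatives tend to $0$ as $x\to0$. Since $m$ is comparable to $\delta'$, we have $K\ge\delta/(C\delta')-1$. For small $x$ we also have $\delta\ge x^2e^{-1/x}/C$. Let $x_j=1/(j\pi)$. On the interval $|x-x_j|\le x_j^2e^{-2j\pi}$ we have $\delta'\le Ce^{-5j\pi}$. So the integral of $\delta/\delta'$ over that interval is at least $j^{-4}e^{2j\pi}/C$. It follows that
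$$
\int_x^1K\ge e^{1/x}/C-C.
$$
On the other hand, $K$, $m^{-1/2}$ and each of their derivatives are bounded by $e^{C/x}$, for some $C$ depending on the order. This proves the claim.

Set $U=\int_0^xp$ and $V=U\circ\phi^{-1}$. Both are smooth on $[0,1]$ and vanish to infinite order at $0$. For $x>0$ they satisfy $U',V'>0$ and $U>V>0$. Define $g$ on $[0,U(1)]$ by $g(U)=U''+bU'$, and extend it smoothly to larger values. Then $u=U(x)$ and $v=V(x)$ have the required properties. \hfill$\Box$

\section{Open problems}

The function $F$ in Theorem \ref{count} is only Lipschitz in $(p,M)$. The construction depends on its being nonlinear at arbitrarily small scales.

\begin{problem} Is the answer to Question \ref{q2} yes if $F$ is continuous in $s$ and smooth in $(p,M)$, uniformly in $s$?
\end{problem}

H\"older continuity of $\nabla^2u$ was used in Propositions \ref{crit} and \ref{flat}, and nowhere else.

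\begin{problem} Does Theorem \ref{main} hold for solutions which are only $C^2$?
\end{problem}

To compare a solution with a constant solution $c$, a one-sided bound on $F(s,0,0)$ is enough.

\begin{problem} Can Condition Z be replaced by the assumption that
$$
\operatorname{sign}(s-c)\,F(s,0,0)\ge-C|s-c|\log^2|s-c|
$$
near each zero $c$ of $F(\cdot,0,0)$?
\end{problem}

\end{document}
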